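# The regularity of a projective toric variety is asymptotically at most its degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective toric variety, not necessarily normal, of degree $V\ge2$. We prove that in each fixed dimension its Castelnuovo–Mumford regularity is at most $(1+o(1))V$. The constant $1$ is optimal, and is the one predicted by the Eisenbud–Goto conjecture. We also prove that $\operatorname{reg}X\le(\dim X+1)(V-1)$ and $\operatorname{reg}X<2V^2$ always hold. The best previous bound in terms of the degree alone was $V^V(V-1)$. As an application we obtain asymptotic forms of the conjectured stabilization bounds for iterated sumsets.

## 1. Introduction

Let $A=\{a_1,\dots,a_n\}$ be a set of distinct vectors generating $\mathbb Z^d$, and suppose that a linear form $\deg$ takes the value $1$ on all of them. Over any field $\Bbbk$, put $R=\Bbbk[\mathbb NA]=\Bbbk[x_1,\dots,x_n]/I_A$. The toric variety $X=\operatorname{Proj}R\subset\mathbb P^{n-1}$ has dimension $d-1$ and codimension $c=n-d$. Its degree $V$ is the normalized volume of $\operatorname{conv}A$. Its regularity is $\operatorname{reg}X=\operatorname{reg}I_A=\operatorname{reg}R+1$.

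The circuits of $A$ have degree at most $V$ and define $X$ as a set, but they need not generate $I_A$. Bogart, Jensen and Thomas [BJT] study this failure. The central quantitative question is how far beyond the degree bound for circuits one must go. Sturmfels [S2, §4] posed the toric cases of two conjectures: that $I_A$ is generated in degrees at most $V$, and the stronger conjecture of Eisenbud and Goto [EG],
$$\operatorname{reg}X\le V-c+1. \tag{EG}$$
For general varieties, McCullough and Peeva [MP] showed that no polynomial in the degree bounds the regularity. The toric case remains open [CH].

### Previous results

The inequality (EG) is known for curves [GLP], for toric varieties of codimension two [PS], in the Cohen–Macaulay case [EG], and for certain classes in which $\operatorname{conv}A$ is a simplex, for example [HH, N]. For every simplex, Hoa and Stückrad [HS] proved a bound of order $d(V-c)$.

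For arbitrary toric varieties the best bounds were the following.

* $\operatorname{reg}X\le ncV$, due to Sturmfels [S2], and improved to $ncV/2$ in [PS].
* $\operatorname{reg}X\le V^V(V-1)$, due to Caviglia and Hilmer [CH] in 2026.

Even for surfaces, the first bound can be cubic in $V$.

### New results

**Theorem A.** Every projective toric variety of degree $V\ge2$ satisfies
$$\operatorname{reg}X\le\min\{\,d(V-1),\ \ c(c+1)V+1,\ \ (2V-1)(V-1)\,\}.$$

**Theorem B.** For every $d$ and $\varepsilon>0$ there is a $V_0$ such that every projective toric variety of dimension $d-1$ and degree $V\ge V_0$ satisfies
$$\operatorname{reg}X\le(1+\varepsilon)V.$$
In particular, $I_A$ is generated in degrees at most $(1+\varepsilon)V$.

There is no hypothesis on the singularities or the codimension. Hypersurfaces have $\operatorname{reg}X=V$, so the constant $1$ cannot be lowered. If the dimension is bounded and $c/V\to0$, Theorem B gives
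$$\operatorname{reg}X\le(1+o(1))(V-c+1).$$
This applies in particular to all toric varieties in a fixed projective space.

For sumsets, let $B\subset\mathbb Z^e$ be finite, with $B-B$ generating $\mathbb Z^e$, and put $V=e!\operatorname{vol}(\operatorname{conv}B)$. Let $NB$ be the $N$-fold sumset. The threshold $N_{\rm Kh}$ is the point from which $|NB|$ is a polynomial in $N$. The threshold $N_{\rm Str}$ is the point from which
$$NB=\{y\in N\operatorname{conv}B:\ Na-y\in\mathbb N(a-B)\text{ for every vertex }a\}.$$
Granville, Smith and Walker [GSW] proved $N_{\rm Kh}\le|B|^2V$. In terms of $V$ and the number $k$ of vertices, they proved $N_{\rm Str}\le(e+1)(k-e)V^2$. They suggested that $N_{\rm Str}\le V$.

**Corollary C.** If $V\ge 2$, both thresholds are less than $(e+1)V$. For fixed $e$, both are at most $(1+o(1))V$.

For $N_{\rm Kh}$ this is asymptotically optimal, since $N_{\rm Kh}=V-e-1$ when $|B|=e+2$ [CG].

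We do not prove the exact inequality (EG). In particular, we do not recover the term $-c$ when $c$ is comparable to $V$. The proof of Theorem B uses compactness and gives no explicit $V_0$.

### Method

The main new tool is a division lemma (§3). It extends Gomory's pigeonhole argument [G] from the finite group of one simplex to a whole triangulation. In that setting there is no group, and Hall's marriage theorem is used to keep the pigeonhole walk from getting stuck. Theorem A follows by a degeneration (§4).

To remove the factor $d$, we prove an asymptotic division lemma for several variables at once (§5). We then show that only boundedly many points of $A$ matter (§6), and pass from division to syzygies by slicing a fiber (§7). The use of the Steinitz lemma in §6 follows Eisenbrand and Weismantel [EW]. A different trade-off between support size and integrality gap appears in [ACH].

## 2. Configurations and volumes

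We need to allow torsion and repeated points in auxiliary constructions. A *configuration* is a list $A=(a_1,\dots,a_n)$ generating an abelian group $G$ of rank $d$, with a homomorphism $\deg:G\to\mathbb Z$ such that all $\deg a_i=1$.

Write $Am=\sum m_ia_i$. Let $L=\{v\in\mathbb Z^n:Av=0\}$ be the relation lattice, and $L_{\mathbb R}$ its real span. Let $P$ and $C$ be the convex hull and the cone of $A$ in $G_{\mathbb R}=G\otimes\mathbb R$. For $F\subset[n]$ and $x\in\mathbb R^n$, put $a_F=\sum_{i\in F}a_i$ and $x(F)=\sum_{i\in F}x_i$. A *circuit* of a rational subspace of $\mathbb R^n$ is a nonzero primitive integer vector in it with minimal support.

Normalize volume so that the simplex on a basis $\sigma\subset A$ of $G_{\mathbb R}$ has volume $\operatorname{Vol}\sigma=[G:\mathbb Z\sigma]$. Put
$$V=V(A)=\operatorname{Vol}P,\qquad V_q=\operatorname{Vol}\operatorname{conv}\{a_i:i\ne q\}\le V.$$
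Both are integers. The number $V_q$ is measured with respect to $G$, whereas $V(A\setminus q)$ is measured with respect to the group generated by $A\setminus q$.

To *merge* $a_i$ and $a_j$ is to pass to $G/\mathbb Z(a_i-a_j)$ and identify the two indices. The new relation lattice is the image of $L$ under the map that adds these two coordinates.

**Lemma 1.**

1. Let $\{v_q:v\in L\}=h\mathbb Z$ with $h\ge0$. If $h\ge1$, then $V_q=hV(A\setminus q)$. If $h=0$, then $V(A\setminus q)=V$. Thus deleting points does not increase $V$.
2. Merging does not increase $V$. If $a_i-a_j$ has infinite order and lies in $\rho(P-P)$, the merged configuration has volume at most $\rho V$.
3. $A$ has at most $V+d-1$ distinct images in $G_{\mathbb R}$.
4. If $G$ is torsion-free, the maximal minors of a basis of $L$ and the entries of the circuits of $L_{\mathbb R}$ have absolute value at most $V$.

*Proof.* (1) We have $G/\mathbb Z(A\setminus q)\cong\mathbb Z/h\mathbb Z$. If $h=0$, then $P$ is a pyramid of height one.

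(2) Put $z=a_i-a_j$. If $z$ is torsion, merging divides $V$ by its order. Otherwise let $P'$ be the projection of $P$ along $z$. The polytope $P$ contains a translate of the segment $[0,z/\rho]$. Steiner symmetrization along $z$ shows that its volume is at least that of a pyramid with base $P'$ and altitude $z/\rho$. In our normalization this reads $V\ge V'/\rho$, where $V'$ is the merged volume. One may always take $\rho=1$.

(3) Triangulate $P$ using all the points. Each point after the first $d$ adds at least one simplex.

(4) The maximal minors of a basis of $L$ are, up to sign, the complementary minors of $A$. These are volumes of simplices in $P$. The bound on circuits follows from Cramer's rule. ∎

## 3. The division lemma

**Lemma 2.** Let $A$ be a configuration. Let $m\in\mathbb N^n$ and $x\in\mathbb R^n_{\ge0}$ satisfy $x-m\in L_{\mathbb R}$. Suppose that $g=x_q-m_q$ is positive and $g\ge V_q$. Then there is $m'\in\mathbb N^n$ with
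$$m'-m\in L\qquad\text{and}\qquad1\le m'_q-m_q\le V.$$

*Proof.* Subtracting $m_q$ from the $q$-th coordinates of $m$ and $x$, we may assume $m_q=0$. Put $b=Am$.

*States.* For each facet $F$ of $C$ not containing $a_q$, let $h_F$ be the linear form that vanishes on $F$ and has $h_F(a_q)=1$. Put $\operatorname{ord}=\min_Fh_F$. Note that $h_F(b)\ge g$.

Triangulate each such facet using points of $A$, and adjoin $a_q$ to each simplex. This gives bases $\sigma$ whose cones cover $C$ and have disjoint interiors. Write $h_\sigma=h_F$ when $\sigma$ comes from $F$. On the interior of $\operatorname{cone}\sigma$, the minimum defining $\operatorname{ord}$ is attained only at $F$, and $\operatorname{ord}$ is the coefficient of $a_q$ in the basis $\sigma$.

Choose $\xi\in G_{\mathbb R}$ so that no point $\xi+y$ with $y\in G$ lies on a hyperplane spanned by points of $A$. Define
$$Y_\sigma=\Big\{y\in G:\ \xi+y=\sum_{i\in\sigma}\theta_ia_i\text{ in }G_{\mathbb R},\ 0<\theta_i<1\Big\}.$$
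This is a set of representatives for $G/\mathbb Z\sigma$. Hence the disjoint union $Y=\bigsqcup Y_\sigma$ has exactly $V$ elements.

*Matching.* Let $i\ne q$. The number $\operatorname{Vol}(\sigma)h_\sigma(a_i)$ is the volume of the simplex obtained from $\sigma$ by replacing $a_q$ with $a_i$. These simplices have the common apex $a_i$, and their bases are non-overlapping pieces of $\partial P$. They therefore have disjoint interiors, and none of them uses $a_q$. So
$$\sum_\sigma\operatorname{Vol}(\sigma)\,h_\sigma(a_i)\le V_q\le g. \tag{1}$$

Let each $y\in Y_\sigma$ send the weight $m_ih_\sigma(a_i)/h_\sigma(b)$ to the index $i$. Each $y$ sends total weight $1$. By (1), the index $i$ receives total weight at most $m_i$. Hall's theorem, applied with $m_i$ copies of each $i$, gives a map $\iota:Y\to[n]$ such that
$$|\iota^{-1}(i)|\le m_i\ \text{ for all }i,\qquad h_\sigma(a_{\iota(y)})>0\ \text{ for }y\in Y_\sigma.$$

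*The walk.* For $y\in Y_\sigma$, the point $\xi+y+a_{\iota(y)}$ lies in the interior of a unique $\operatorname{cone}\sigma'$. Taking integer parts of its coordinates gives an identity in $G$,
$$y+a_{\iota(y)}=y'+Aw(y),\qquad y'\in Y_{\sigma'},\quad w(y)\in\mathbb N^{\sigma'}. \tag{2}$$
Adding $a_{\iota(y)}$ strictly increases $h_\sigma$ and decreases no $h_F$. Since $h_\sigma$ alone attains the minimum at $\xi+y$,
$$\operatorname{ord}(\xi+y)<\operatorname{ord}(\xi+y+a_{\iota(y)})=\operatorname{ord}(\xi+y')+w(y)_q. \tag{3}$$

The map $y\mapsto y'$ has a cycle, of some length $\ell\le V$. Summing (2) over this cycle gives $Ap=Aw$ with $p,w\in\mathbb N^n$. The states of the cycle are distinct, so $p\le m$. Summing (3) gives $w_q\ge1$, and taking degrees gives $w_q\le\ell$. Take $m'=m-p+w$. ∎

**Corollary 3.** If $b\in\mathbb NA$ and $b-ga_q\in C$ for some positive real $g\ge V_q$, then $b-a_q\in\mathbb NA$.

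*Proof.* Write $b=Am$. If $m_q=0$, apply Lemma 2. ∎

## 4. Proof of Theorem A

Now let $A$ be as in §1. For $S\subset[n]$, write $H_i(S;M)$ for the Koszul homology of a module $M$ on the variables indexed by $S$. If $S$ contains the vertices of $P$, then $R$ is finite over the polynomial ring on $S$. Regularity can be computed from local cohomology, so it is the same over this ring:
$$\operatorname{reg}R=\max\{\deg b-i:\ H_i(S;R)_b\ne0\}. \tag{4}$$

For $q\in S$, the Koszul complex is the mapping cone of multiplication by $x_q$. This gives the following criterion.

> **(K)** If $x_q:M_{b-a_F-a_q}\to M_{b-a_F}$ is bijective for all $F\subset S\setminus q$, then $H_*(S;M)_b=0$.

If $V=2$, then $X$ is a quadric hypersurface and the theorem is clear. Assume $V\ge3$. Deleting a point that occurs in no relation changes none of $\operatorname{reg}X$, $c$ and $V$, and it lowers $d$. So we may assume that every point occurs in a relation. Then $V_q\ge1$ for all $q$.

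### The first bound

Let $S$ be the set of vertices of $P$. Choose a regular triangulation $T$ of $P$ with vertex set $S$. Let $f$ be a convex piecewise linear function on $C$ whose domains of linearity are the cones of $T$. Then $f(b+b')\le f(b)+f(b')$, with equality exactly when $b$ and $b'$ lie in a common cone.

Filter $R$ by $f$. The associated graded ring $R'$ has a basis of elements $[b]$, for $b\in\mathbb NA$. The product $[b][b']$ is $[b+b']$ if $b$ and $b'$ lie in a common cone, and is zero otherwise. Each multigraded piece of the Koszul complex is finite-dimensional, so
$$\dim H_i(S;R)_b\le\dim H_i(S;R')_b.$$

Next filter $R'$ by the dimension of the smallest cone of $T$ containing $b$. The successive quotients are direct sums of the modules
$$M_\tau=\operatorname{span}\{[b]:\ b\in\mathbb NA\cap\operatorname{relint}\operatorname{cone}\tau\},\qquad\tau\in T.$$
The variables in $S\setminus\tau$ act on $M_\tau$ by zero. They only tensor its Koszul homology with an exterior algebra, which does not change the values of $\deg b-i$. By (4) and the long exact sequences, $\operatorname{reg}R\le\deg b$ for some $\tau$ and $b$ with $H_*(\tau;M_\tau)_b\ne0$.

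Write $b=\sum_{q\in\tau}\nu_qa_q$. If $\nu_q\ge V_q$ and $\nu_q>1$ for some $q$, then Corollary 3 verifies the hypothesis of (K) for $M_\tau$. This is a contradiction. Hence
$$\nu_q<V_q\quad\text{or}\quad\nu_q\le1\qquad\text{for every }q\in\tau. \tag{5}$$
A vertex has $V_q\le V-1$, so every $\nu_q<V-1$. Thus $\operatorname{reg}R<d(V-1)$, which is the first bound.

### The second bound

By (5) it suffices to show that $\sum_qV_q\le c(c+1)V$.

For a triangulation $T$ of $P$ with vertices in $A$, let $\chi_T(q)$ be the total volume of the maximal simplices that do not use $q$. The vector $\chi_T$ is nonnegative and has coordinate sum $cV$. The sum $\sum_q(V-\chi_T(q))a_q$ equals $dV$ times the centroid of $P$. So all the $\chi_T$ lie in one translate of $L_{\mathbb R}$, and they span a space of dimension at most $c+1$.

Choose among them a basis $(\chi^k)$ of this space with the largest absolute determinant. By Cramer's rule, every $\chi_T$ is a combination of the $\chi^k$ with coefficients in $[-1,1]$. Hence $\chi_T\le\sum_k\chi^k$ coordinatewise. For each $q$, extending a triangulation of $A\setminus q$ gives a $T$ with $\chi_T(q)\ge V_q$. Summing over $q$ proves the claim.

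### The third bound

By the first bound it suffices to prove $n\le2V$. We use induction on $c$. If $c=1$, then $I_A$ is generated by one binomial of degree $V$, which involves at most $2V$ variables.

Let $c\ge2$ and choose a vertex $a_q$. Put $L'=\{v\in L:v_q=0\}$. Let $J$ be the set of coordinates that vanish on $L'$, and put $k=|J|$ and $V'=V(A\setminus J)$. By induction $n-k\le2V'$, and $V'\ge2$ by Lemma 1(3). It remains to show that $V\ge V'+k/2$.

Lemma 1(1) gives $V'=V(A\setminus q)\le V_q\le V-1$. This settles $k\le2$.

For $k\ge3$, let $z\in L$ generate $L/L'\cong\mathbb Z$. Its coordinates in $J$ are nonzero, so $\lceil k/2\rceil$ of them have the same sign. Merge the corresponding points, and apply Lemma 1(1) to the merged point. It has $h\ge\lceil k/2\rceil$, and deleting it leaves the relation lattice $L'$. Therefore
$$V\ge\lceil k/2\rceil V'\ge V'+k/2.\qquad∎$$

## 5. Division by several variables

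In this section and in §7, all objects belong to a sequence along which a parameter $t$ tends to infinity. We pass to subsequences freely. For vectors $v=O(t)$ in a fixed $\mathbb R^n$, we write $\bar v=\lim v/t$.

**Proposition 4.** Fix $n$ and $Q\subset[n]$. Consider a sequence of torsion-free configurations of $n$ points with $V\le t$, and vectors $m\in\mathbb N^n$ with $m=O(t)$. Suppose that
$$\max\{m'(Q):\ m'\in\mathbb N^n,\ Am'=Am\}=o(t).$$
Then
$$\max\{x(Q):\ x\in\mathbb R^n_{\ge0},\ Ax=Am\}\le(1+o(1))t.$$

*Proof.* Call $v\in L_{\mathbb R}$ *admissible* if $m+v\ge0$. By hypothesis, admissible integer vectors satisfy $\bar v(Q)=0$.

Suppose that along some subsequence there are admissible vectors $u$ with $\bar u(Q)>1$. Choose the subsequence and $u$ so that the sign pattern of $u$ is constant and its support is as small as possible. Delete the points outside this support. Then decrease $m$ so that $m_i=\lceil\max(-u_i,0)\rceil$. These operations create no new admissible vectors.

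Put $E=\operatorname{supp}\bar u$ and
$$K=\{v\in L_{\mathbb R}:\ v_iu_i\ge0\text{ for all }i\}.$$
The extreme rays of the pointed cone $K$ are spanned by circuits $r_1,\dots,r_k$. These are $O(t)$ by Lemma 1(4). We may assume that their supports and the face lattice of $K$ are constant.

**Step 1: every ray is long.** Let $\mu_j$ be the largest number with $|\mu_jr_j|\le|u|$ coordinatewise. The vector $u-\mu_jr_j$ is admissible and has smaller support. By minimality,
$$\lim\mu_jr_j(Q)/t>0.$$
If $\mu_j\ge1$, the admissible integer vector $\lfloor\mu_j\rfloor r_j$ contradicts the hypothesis. So $\mu_j<1$. It follows that $\bar r_j(Q)>0$ and that $\mu_j$ is bounded away from zero.

Consequently $\operatorname{supp}\bar r_j\subset E$. Also, each $|u_i|$ is bounded away from zero, because each coordinate is nonzero on some integer vector $r_j$.

Every $v\in K$ with $v=O(t)$ is a nonnegative combination of the $r_j$ with bounded coefficients. Thus $\bar v\in\operatorname{cone}(\bar r_1,\dots,\bar r_k)$, and $\bar v(Q)>0$ unless $\bar v=0$. We obtain:
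$$\text{if }v\in K\cap L\text{ and }|v|\le|u|\text{ coordinatewise, then }\bar v=0. \tag{6}$$

**Step 2: the rays are parallel modulo fixed relations.** Let $r_i$ and $r_j$ span a two-dimensional face of $K$. If $\bar r_i$ and $\bar r_j$ are proportional, the factor is positive. Suppose that they are independent.

The lattice $\Lambda=L\cap(\mathbb Rr_i+\mathbb Rr_j)$ is the relation lattice of the subconfiguration on $\operatorname{supp}r_i\cup\operatorname{supp}r_j$. By Lemma 1, it has determinant $O(t)$. For a small fixed $\delta>0$, the parallelogram
$$\{\alpha r_i+\beta r_j:\ \delta\le\alpha,\beta\le2\delta\}$$
eventually misses $\Lambda$, by (6). It contains a disc of radius proportional to $t$. So the second successive minimum of $\Lambda$ is at least a constant times $t$. By Minkowski's second theorem, the first minimum is bounded.

Along a subsequence, therefore, a fixed integer vector $w\ne0$ lies in every $\Lambda$. Write $w=\alpha\bar r_i+\beta\bar r_j$. Its support lies in $E$. If $\alpha\beta\ge0$, then one of the vectors $\pm\lfloor\delta't\rfloor w$ violates (6) for a small $\delta'>0$. Hence $\alpha\beta<0$.

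Let $W\subset\mathbb R^E$ be the span of all the vectors $w$ obtained in this way. It is a fixed rational subspace, and $W\cap\mathbb Z^n\subset L$ because $L$ is saturated. The graph of rays and two-dimensional faces of $K$ is connected. So all the $\bar r_j$ are positive multiples of one another modulo $W$.

Since $\bar u\in\operatorname{cone}(\bar r_1,\dots,\bar r_k)$, it follows that $\bar u$ is a convex combination of positive multiples of the $\bar r_j$, each congruent to $\bar u$ modulo $W$. One of these multiples, say $z\in\mathbb R_{>0}\bar r_j$, satisfies
$$z\equiv\bar u\pmod W,\qquad z(Q)\ge\bar u(Q)>1.$$

We have $\bar u\notin W$, since otherwise a point of $W\cap\mathbb Z^n$ within $O(1)$ of $t\bar u/2$ would violate (6). No nonzero vector of $W$ is supported in $\operatorname{supp}z$: such a vector would be proportional to the circuit $r_j$, hence to $z$, forcing $\bar u\in W$. We can therefore choose $D\subset E\setminus\operatorname{supp}z$ such that the projection $W\to\mathbb R^D$ is an isomorphism.

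**Step 3: the small coordinates control the direction.** We claim:
$$\text{if }v\in L_{\mathbb R},\ v=O(t),\text{ and }m_i+v_i\ge0\text{ for all }i\notin E,\text{ then }\bar v\in\mathbb Rz+W. \tag{7}$$

It suffices to prove that $v_i=O(|u_i|)$ for all $i$. Indeed, $v+\kappa u$ then lies in $K$ for a constant $\kappa$, so $\bar v$ lies in the span of the $\bar r_j$.

The estimate is clear on $E$. Off $E$ we have $v_i\ge-m_i$, and $m_i=O(|u_i|)$ by Step 1. So the only possible failure is that $\rho=\max_iv_i/|u_i|$ tends to infinity. There are two cases.

* Suppose that $v_i/|u_i|\to\infty$ for some $i$ with $u_i<0$. Put $\theta=|u_i|/(|u_i|+v_i)$, so that $\theta\to0$, and put $u'=(1-\theta)u+\theta v$. Then $u'_i=0$ and $m+u'\ge0$ off $E$. For $l\in E$ we have $u'_l/u_l\to1$.
* Otherwise put $u'=u-v/\rho$. Where $u$ is positive, $u'$ is nonnegative, and one of these coordinates vanishes. Where $u_l<0$, we have $u'_l/u_l\to1$.

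In either case, multiplying $u'$ by a suitable factor $1-o(1)$ makes it admissible. The result has limit $\bar u$ and smaller support than $u$. This contradiction proves (7).

**Step 4: merge and divide.** Add a vector of $W$ to $u$ to obtain $u^*\in L_{\mathbb R}$ vanishing on $D$. Then $u^*=u$ off $E$, and $\overline{u^*}=z$.

Delete the points in $D$. Merge the points of $(E\setminus D)\cap Q$ into one point $q$, and merge the other points of $E\setminus D$ into one point $p$. Both classes are nonempty, because $z(Q)>0$ and the coordinates of $z$ sum to zero. By Lemma 1, the resulting configuration has volume at most $t$.

In this configuration let $m^*$ equal $m$ off $E$, equal $0$ at $q$, and be a sufficiently large integer at $p$. Adding the image of $u^*$ to $m^*$ gives a nonnegative real point. Its $q$-th coordinate is $(2\gamma+1+o(1))t$, where
$$\gamma=(z(Q)-1)/2>0.$$

Starting from $m^*$, apply Lemma 2 repeatedly with this real point. The lemma applies as long as the $q$-th coordinate is below $\gamma t$. Each application raises that coordinate by at least $1$ and at most $t$. Lift the resulting relation to $L$. We obtain $v\in L$, vanishing on $D$, such that
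$$m_i+v_i\ge0\quad(i\notin E),\qquad\gamma t\le v(Q\cap E)\le(\gamma+1)t. \tag{8}$$

Apply (7) to $v'=v\cdot\min(1,t/\|v\|_1)$. The limit $\overline{v'}$ is nonzero, lies in $\mathbb Rz+W$, and vanishes on $D$. So it is a nonzero multiple of $z$. Since $z(Q\cap E)\ne0$, (8) shows that the scaling factor is bounded away from zero. Hence $v=O(t)$ and $\bar v=\lambda z$. By (8) again, $0<\lambda<1$.

Finally, add to $v$ a point of $W\cap\mathbb Z^n$ within $O(1)$ of $\lambda t(\bar u-z)$. The new integer relation agrees with $v$ off $E$ and has limit $\lambda\bar u$. It is therefore eventually admissible. But $\lambda\bar u(Q)>0$, contrary to the hypothesis. ∎

## 6. A large failure of division involves few points

Let $A\subset\mathbb Z^d$ again consist of distinct points. For $b\in C$ and $g>0$, put
$$Z_g(b)=\{i:\ b-ga_i\in C\}.$$

**Lemma 5.** For every $d$ and $\eta>0$ there is an $s\ge 2$ such that the following holds whenever $V$ is sufficiently large. Suppose that $b=Am$ with $m\in\mathbb N^n$, that $q\in Z_{\eta V}(b)$, and that $b-a_q\notin\mathbb NA$. Then
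$$|\operatorname{supp}m|<s\qquad\text{and}\qquad|Z_{\eta V}(b)|<s.$$

*Proof.* Use the norm whose unit ball is $\operatorname{conv}(A\cup-A)$. Choose a basis $\sigma\subset A$ of largest volume. Every point of $A$ has coordinates in $[-1,1]$ in this basis. Hence every ball of radius $2d+1$ contains at most $\kappa V$ lattice points, where $\kappa=(4d+3)^d$.

We use the Steinitz lemma in the following form [GS]. Vectors of norm at most $1$ and sum zero in a $d$-dimensional normed space can be ordered so that all partial sums have norm at most $d$.

Let $z$ be a sum of $\ell$ points indexed by $Z_{\eta V}(b)$, one of which is $a_q$. Put $N=\lfloor\eta V/\ell\rfloor$. By convexity, $b-Nz\in C$. Write $b-Nz$ as $Aw$, with $w\in\mathbb N^n$, plus at most $d$ fractional terms $\theta_ia_i$ with $0<\theta_i<1$.

Apply the Steinitz lemma to the list consisting of $m_i$ copies of each $a_i$, $N\ell$ copies of $-z/\ell$, $w_i$ copies of each $-a_i$, and the terms $-\theta_ia_i$. Then remove the fractional terms. For $1\le j\le N$, let $y_j$ be the partial sum just after the $j\ell$-th copy of $-z/\ell$. These are lattice points of norm at most $2d$. For $j<l$,
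$$y_l-y_j=Ap-(l-j)z-Aw', \tag{9}$$
where $w'\in\mathbb N^n$, and $p\le m$ counts the positive terms between these two positions. The assumption $b-a_q\notin\mathbb NA$ implies that
$$Ap'\notin a_q+\mathbb NA\qquad\text{whenever }p'\in\mathbb N^n,\ p'\le m. \tag{10}$$

*The support of $m$.* Take $z=a_q$. Consider two disjoint blocks of $\lfloor N/2\rfloor$ consecutive indices $j$. They span disjoint stretches of the list. For one of the blocks, at least half of the indices $i\in\operatorname{supp}m$ have a copy of $a_i$ outside its stretch.

For these $i$, and for $j$ in that block, the points $y_j+a_i$ are distinct. Indeed, suppose that $y_l+a_i=y_j+a_{i'}$ with $l>j$. Then (9) gives $Ap+a_i\in a_q+\mathbb NA$. Because of the extra copy of $a_i$, this contradicts (10). Counting lattice points gives
$$\tfrac12|\operatorname{supp}m|\,\lfloor N/2\rfloor\le\kappa V.$$
This bounds the support in terms of $d$ and $\eta$.

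*The set $Z_{\eta V}(b)$.* Fix an integer $k$ with $k^2\eta>2\kappa(2k+1)$. The number of sets of diameter $1/k$ needed to cover the unit ball is bounded in terms of $d$ and $k$. So if $Z_{\eta V}(b)$ is large enough, it contains $2k$ points other than $a_q$ that form a set of diameter at most $1/k$. Let $z$ be their sum plus $a_q$.

The $k$-element subsets of these $2k$ points have at least $k^2+1$ distinct sums $\zeta$. To see this, order $\mathbb Z^d$ lexicographically, and move from the lowest subset to the highest by shifting one element one place at a time. All these sums lie in a ball of radius $1$.

The points $y_j-\zeta$ are distinct. Indeed, $y_l-\zeta=y_j-\zeta'$ with $l>j$ would give
$$Ap=\big((l-j)z-\zeta'\big)+\zeta+Aw'\in a_q+\mathbb NA,$$
contradicting (10). Thus $k^2\lfloor\eta V/(2k+1)\rfloor\le\kappa V$. This is false for large $V$. ∎

## 7. Proof of Theorem B

Suppose that the theorem fails. Then there are $d$, a number $0<\varepsilon\le1$, and a sequence of configurations with $t=V\to\infty$ and
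$$\operatorname{reg}R\ge(1+\varepsilon)t.$$
Put $\eta=\varepsilon/(2d)$. Let $s$ be the constant of Lemma 5 for $d$ and $\eta/4$.

**Step 1: reduction to $o(t)$ variables.** Call $a\in A$ *crowded* if $2a-a'\in C$ for at least $s$ points $a'\in A$. Let $U$ index the points that are not crowded. It contains all the vertices.

Each line contains at most $2s$ points of $U$. Indeed, suppose that $a$ has at least $s$ points of $A$ on each side of it on the line. Reflection in $a$ maps the points on the side of the nearer extreme point into $P$, so $a$ is crowded.

We claim that $|U|=o(t)$. If not, $|U|/t$ is bounded away from zero along a subsequence. The translates $a+\rho P$ all lie in $(1+\rho)P$. Comparing volumes gives two distinct points with difference in $\rho(P-P)$, where $\rho\to0$. Merge them. By Lemma 1(2) and (3), $A$ is covered by at most $\rho t+d$ parallel lines. Hence $|U|\le2s(\rho t+d)=o(t)$, a contradiction.

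**Step 2: reduction to boundedly many variables.** By (4), there are $b$ and $i$ with $H_i(U;R)_b\ne0$ and $\deg b-i=\operatorname{reg}R$. Start with $S=U$. If some $j\in S$ is not in $Z_{\eta t}(b)$, use the exact sequence
$$H_i(S\setminus j;R)_b\longrightarrow H_i(S;R)_b\longrightarrow H_{i-1}(S\setminus j;R)_{b-a_j}.$$
It lets us replace $(S,b,i)$ by $(S\setminus j,b,i)$ or by $(S\setminus j,b-a_j,i-1)$, keeping the homology nonzero. The value $\deg b-i$ is unchanged, and $Z_{\eta t}(b)$ can only shrink. When the process stops,
$$H_*(S;R)_b\ne0,\qquad S=U\cap Z_{\eta t}(b),\qquad(1+\varepsilon)t\le\deg b=O(t).$$
The upper bound follows from Theorem A and $i\le|U|$. The set $S$ is nonempty, because $b$ is a nonnegative combination of at most $d$ vertices.

By (K), for each $j\in S$ there is $F_j\subset S\setminus j$ such that
$$b_j:=b-a_{F_j}\in\mathbb NA,\qquad b_j-a_j\notin\mathbb NA. \tag{11}$$
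Since $F_j\subset Z_{\eta t}(b)$, we have $\frac{|F_j|}{\eta t}b-a_{F_j}\in C$. As $|F_j|=o(t)$, it follows that $b_j-b/2\in C$. Hence
$$Z_{\eta t/2}(b)\subset Z_{\eta t/4}(b_j).$$
Lemma 5 now shows that $|Z_{\eta t/2}(b)|<s$. It also shows that $b_j=Am^j$ for some $m^j\in\mathbb N^n$ with support of size less than $s$.

No point $a$ of $Z_{\eta t}(b)$ is crowded. For if $2a-a'\in C$, then
$$b-\tfrac{\eta t}2a'=(b-\eta ta)+\tfrac{\eta t}2(2a-a')\in C,$$
and fewer than $s$ points $a'$ have this property. Therefore
$$S=Z_{\eta t}(b)\qquad\text{and}\qquad|S|<s.$$

Every vertex of the real fiber $\{x\ge0:Ax=b\}$ has at most $d$ nonzero coordinates. So every point $x$ of this fiber satisfies
$$x(S)\ge\deg b-d\eta t\ge(1+\varepsilon/2)t. \tag{12}$$
For each $j\in S$, choose a vertex of the fiber that maximizes $x_j$. The average $x^*$ of these vertices has support of size at most $ds$, and $x^*_j\ge\eta t/s$ for all $j\in S$.

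Let $A'$ be the subconfiguration on the union of the supports of $x^*$ and the $m^j$. It contains $S$, it has bounded size $n'$, and $V(A')\le t$. We may assume that $n'$ is constant. From now on we work in $A'$. Let $\mathcal P\subset\mathbb R^{n'}_{\ge0}$ be its real fiber over $b$.

**Step 3: slicing the fiber.** The relation lattice $L'$ of $A'$ has determinant $O(t)$ by Lemma 1(4). Its rank $r$ is positive, since $\mathcal P$ contains both $x^*$ and the point $m^j+\mathbf 1_{F_j}$, whose $j$-th coordinate is zero.

Minkowski's second theorem gives independent vectors $v_1,\dots,v_r\in L'$, in order of increasing length, whose lengths have product $O(t)$. Let $H$ be the span of $v_1,\dots,v_{r-1}$. The maximal minors of these $r-1$ vectors are $O(t^{(r-1)/r})$. Hence all circuits of $H$ are $o(t)$.

Choose a linear form $\psi$ whose kernel on $L'_{\mathbb R}$ is $H$. Choose $M\ge1$ with $M=o(t)$ such that all entries of circuits of $H$ have absolute value at most $M/(2n')$. For $j\in S$, define the compact interval
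$$I_j=\{\psi(x):\ x\in\mathcal P,\ x_j\ge M\}.$$
We claim:
$$\text{if }m\in\mathcal P\text{ is integral and }F_j\subset\operatorname{supp}m,\text{ then }\psi(m)\notin I_j. \tag{13}$$

By (11), such an $m$ has $m_j=0$. Suppose that $x\in\mathcal P$ has $x_j\ge M$ and $\psi(x)=\psi(m)$. Then $x-m\in H$. So $x-m$ is a nonnegative combination of at most $n'$ circuits of $H$ whose nonzero entries have the same signs as those of $x-m$ [S1, Lemma 4.10].

By the choice of $M$, one of these circuits, say $v$, has $v_j>0$ and coefficient at least $2$. Then $m+2v\ge0$, so $m+v\ge m/2$. Thus $m+v$ is an integral point of $\mathcal P$ whose support contains $F_j\cup\{j\}$. This contradicts (11) and proves (13).

**Step 4: a gap larger than the volume.** Let $m^+$ be an integral point of $\mathcal P$ at which $\psi$ is largest. Put
$$Q=\{j\in S:\ m^+_j\ge M\}.$$
We may assume that $Q$ is constant. By (12),
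$$m^+(Q)\ge(1+\varepsilon/2-o(1))t. \tag{14}$$

All the intervals $I_j$ with $j\in Q$ contain $\psi(m^+)$. Choose $q\in Q$ whose interval has the smallest left endpoint.

Let $m\in\mathcal P$ be integral with $F_q\subset\operatorname{supp}m$. If $m_j\ge M$ for some $j\in Q$, then
$$\min I_q\le\min I_j\le\psi(m)\le\psi(m^+).$$
This puts $\psi(m)$ in $I_q$, contradicting (13). Consequently, every integral point of the fiber of $A'$ over $b_q=b-a_{F_q}$ has $Q$-sum at most $sM=o(t)$. This fiber contains the integral point $m^q$.

On the other hand, put $\theta=s/(\eta t)$ and
$$x=(1-\theta)m^++\theta x^*-\mathbf 1_{F_q}.$$
This is a nonnegative real point of the same fiber. By (14), $x(Q)\ge(1+\varepsilon/2-o(1))t$. This contradicts Proposition 4, and Theorem B follows. ∎

## 8. Proof of Corollary C

Take $A=B\times\{1\}$, so that $d=e+1$ and $|NB|=\dim R_N$. Let $\mathfrak m$ be the graded maximal ideal of $R$. Since $H^0_{\mathfrak m}(R)=0$, all local cohomology of $R$ vanishes in degrees $N\ge\operatorname{reg}R$. In these degrees the Hilbert function equals the Hilbert polynomial. Hence $N_{\rm Kh}\le\operatorname{reg}R$.

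The condition $Na-y\in\mathbb N(a-B)$ says that the monomial with exponent $(y,N)$ lies in the localization of $R$ at the variable of the vertex $a$. The vertex variables generate an $\mathfrak m$-primary ideal. So the intersection of these localizations, modulo $R$, is $H^1_{\mathfrak m}(R)$. Hence $N_{\rm Str}\le\operatorname{reg}R$ as well. Now apply Theorems A and B. ∎
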